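\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newenvironment{rmk}{\medskip\noindent{\bf Remark} }{\hfill$\diamondsuit$\bigskip}
\DeclareMathOperator{\Ric}{Ric}
\def\CC{\mathbb{C}}

\begin{document}

\title{Ricci Pinching in K\"ahler Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complete K\"ahler manifold of complex dimension at least two whose
Ricci curvature is non-negative and uniformly pinched is either compact or Ricci-flat.
This settles the K\"ahler case of the higher-dimensional version of Hamilton's pinching
conjecture. Nothing is assumed about the bisectional curvature, the size of the curvature
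tensor, or the volume growth. The result follows from a Liouville theorem for closed
$(1,1)$-forms, which we prove by localizing the Hodge index theorem.
\end{abstract}

A Riemannian manifold $(M,g)$ with scalar curvature $s$ is called {\em Ricci-pinched} if
$$\Ric \geq \varepsilon s\, g\geq 0$$
for some constant $\varepsilon>0$. The eigenvalues of the Ricci tensor at any one point are then
comparable to each other, but their common size may vary from point to point in any way at all,
and may vanish. Myers' theorem therefore does not apply.
Hamilton, who had proved a compactness theorem for pinched convex hypersurfaces \cite{ham},
nevertheless conjectured that a complete Ricci-pinched $3$-manifold with $s>0$ must be compact;
see \cite{cln}. After work of Chen and Zhu \cite{chenzhu} and of Lott \cite{lott}, this was proved
by Deruelle, Schulze and Simon \cite{dss1} when the curvature is bounded, and by Lee and Topping
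\cite{lt1} in general: a complete Ricci-pinched $3$-manifold is compact or flat.
These proofs use the Ricci flow. Huisken and K\"orber \cite{hk} later gave a proof by inverse mean curvature flow.

In higher dimensions, the corresponding question is whether a complete Ricci-pinched manifold must be
compact or {\em Ricci-flat}. Here the Ricci tensor no longer controls the rest of the curvature, and the
compactness theorems of \cite{chenzhu,niwu,lt2,dss2} accordingly impose pinching conditions
on the full curvature tensor. In K\"ahler geometry, the closest results known to us
are gap theorems such as that of Ni \cite{nigap}, which assume non-negative bisectional curvature,
and Liu's criteria for Ricci-flatness \cite{liu}, which assume non-negative Ricci curvature, Euclidean
volume growth, and further conditions at infinity.

In this article, we answer the question for all K\"ahler manifolds. Throughout,
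manifolds are connected, metrics and forms are smooth, and functions are real-valued.

\begin{main}\label{alpha}
Let $(M,g,J)$ be a complete K\"ahler manifold of complex dimension $m\geq 2$. If
$\Ric\geq \varepsilon s\,g\geq 0$ for some constant $\varepsilon>0$, then either $M$ is compact or
$g$ is Ricci-flat.
\end{main}

We are not aware of an earlier proof of this statement, even for $m=2$.
It is false for $m=1$, as a paraboloid shows, and the Eguchi-Hanson metric shows that
``Ricci-flat'' cannot be replaced by ``flat.'' The Appendix shows that the constant
$\varepsilon$ cannot be allowed to decay like $(\log r)^{-1-\delta}$, where $r$ is the distance from a base point and $\delta>0$.

It is helpful to separate the two roles that the Ricci form $\rho$ plays in Theorem \ref{alpha}.
Let $\omega$ be the K\"ahler form of $g$, and define the {\em trace} $\sigma$ of a real $(1,1)$-form
$\gamma$ by $m\,\gamma\wedge\omega^{m-1}=\sigma\,\omega^m$. We call $\gamma$ {\em pinched} if
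$$\gamma\geq \varepsilon\sigma\,\omega\geq 0$$
for some constant $\varepsilon\in(0,1)$. Since the trace of $\rho$ is $s/2$, Theorem \ref{alpha} is the case
$\gamma=\rho$ of the following result. The case in which $\gamma$ is a constant multiple of $\omega$
is the compactness assertion of Myers' theorem.

\begin{main}\label{beta}
Let $(M,g,J)$ be a complete K\"ahler manifold of complex dimension $m\geq 2$. If $\rho\geq\gamma$ for some closed, pinched
$(1,1)$-form $\gamma\not\equiv 0$, then $M$ is compact.
\end{main}

By Bochner's formula, this is in turn a consequence of a Liouville theorem, in which $d\mu$ denotes the Riemannian measure:

\begin{main}\label{gamma}
Let $(M,g,J)$ be a complete non-compact K\"ahler manifold of complex dimension $m\geq 2$ with $\Ric\geq 0$.
Let $\gamma$ be a closed, pinched $(1,1)$-form whose trace $\sigma$ satisfies
\begin{equation}\label{boch}
\int_M \sigma|\nabla u|^2d\mu\leq K\int_M(\Delta u)^2d\mu \qquad \mbox{for all } u\in C_c^\infty(M)
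\tag{$\ast$}
\end{equation}
with some constant $K$. Then $\gamma\equiv 0$.
\end{main}

Our method shares two ingredients with the work of Hein and LeBrun \cite{hl} on the mass of asymptotically locally
Euclidean K\"ahler manifolds. They exploit the fact that $s\,d\mu$ is a constant multiple of
$\rho\wedge\omega^{m-1}$, with both $\rho$ and $\omega$ closed. Subtracting an exact form from
$\rho$ and applying Stokes' theorem then splits the total scalar curvature into a boundary term, which they identify
with the mass, and a cohomological term. They also observe that the intersection form on the $(1,1)$-classes
of a compactification has a single positive direction, and that any one end already accounts for it.

We apply Stokes' theorem and a pointwise Hodge index inequality to the higher powers $\rho^p\wedge\omega^{m-p}$, $2\leq p\leq m$.
Pinching makes these forms comparable to $s^p d\mu$. After subtracting a suitable exact form, we again obtain a boundary term
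and a remainder, and the Lorentz signature gives the remainder a favorable sign. Thus the integral of $s^p$ over a region
is controlled by what happens near its edge. Our manifolds have no asymptotic model and no compactification, however,
so the exact form has to be produced analytically, and this is where most of the work lies.
The resulting estimates are local versions of the Khovanskii-Teissier inequalities \cite{gromov},
and resemble the reverse H\"older inequalities for Jacobians of quasiconformal maps \cite{gehring}.

The case $p=2$ needs only the ordinary Laplacian, and already proves Theorem \ref{gamma} for complex surfaces.
We therefore treat it first. Larger values of $p$ call for Laplacians whose
coefficients involve $\gamma$ itself. To control them, we next show that an inequality of Nash type
passes automatically from one power of the trace to the power two steps higher. We then use this to prove Theorem
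\ref{gamma} in every dimension, and finish by deducing Theorems \ref{alpha} and \ref{beta}.

\section{The Surface Case}\label{surf}

The complex dimension $m\geq 2$ will be arbitrary until Theorem \ref{two}.
We set $d^c=\frac{i}{2}(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$ and
$$dd^cu\wedge\omega^{m-1}=\frac{\Delta u}{2m}\,\omega^m,\qquad
du\wedge d^cu\wedge\omega^{m-1}=\frac{|\nabla u|^2}{2m}\,\omega^m,$$
where $\Delta=\operatorname{div}\nabla$ and $\omega^m=m!\,d\mu$. Integrals are taken over $M$ unless
otherwise indicated. A {\em test function} is a compactly supported Lipschitz function. An integral inequality
that involves at most first derivatives extends from $C_c^\infty$ to test functions by approximation, and we will use
this without comment.

Top-degree wedge products of non-negative $(1,1)$-forms are monotone in each factor. Hence, if a $(1,1)$-form $\Omega$ and a function $w\geq 0$ satisfy
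$\varepsilon w\,\omega\leq\Omega\leq w\,\omega$, then
\begin{equation}\label{comp}
\begin{array}{rcll}
\Omega^j\wedge\omega^{m-j}&\asymp& w^jd\mu &\quad (0\leq j\leq m),\\[3pt]
du\wedge d^cu\wedge\Omega^j\wedge\omega^{m-1-j}&\asymp& w^j|\nabla u|^2d\mu &\quad(0\leq j\leq m-1),
\end{array}
\end{equation}
where $\asymp$ means that each side is at most a constant $C(m,\varepsilon)$ times the other. The expression
$du\wedge d^cv\wedge\Omega^j\wedge\omega^{m-1-j}$ is symmetric in $u$ and $v$, so the Cauchy-Schwarz inequality also gives
\begin{equation}\label{cs}
|du\wedge d^cv\wedge\Omega^j\wedge\omega^{m-1-j}|\leq C(m,\varepsilon)\,w^j|\nabla u||\nabla v|\,d\mu .
\end{equation}

Our substitute for the mass formula is the following inequality. Its first term on the right is the boundary term.

\begin{lem}\label{index}
Let $\omega$ and $\Omega$ be K\"ahler forms on $M$, let $0\leq j\leq m-2$, and set
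$T=\Omega^j\wedge\omega^{m-2-j}$. If $\gamma$ is a closed real $(1,1)$-form and $\chi,u\in C_c^\infty(M)$, then
$$\int\chi^2\gamma^2\wedge T\leq 2\int d\chi\wedge d^cu\wedge\gamma\wedge T+
\int\left[\frac{(\chi\gamma+dd^cu)\wedge\omega\wedge T}{\omega^2\wedge T}\right]^2\omega^2\wedge T .$$
\end{lem}
\begin{proof}
Every real $(1,1)$-form $\alpha$ satisfies the pointwise Hodge index inequality
\begin{equation}\label{alex}
\alpha^2\wedge T\leq\left[\frac{\alpha\wedge\omega\wedge T}{\omega^2\wedge T}\right]^2\omega^2\wedge T .
\end{equation}
Indeed, diagonalize $\omega$ and $\Omega$ simultaneously at a point. The off-diagonal entries of $\alpha$ contribute
non-positively to the left side and not at all to the right. For diagonal $\alpha$, \eqref{alex} is a case of
Alexandrov's inequality \cite{alex} for mixed discriminants,
$$D(A,B,P_1,\ldots,P_{m-2})^2\geq D(A,A,P_1,\ldots,P_{m-2})\,D(B,B,P_1,\ldots,P_{m-2}),$$
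which holds for real symmetric matrices whenever $B$ and the $P_i$ are positive-definite.

Now take $\alpha=\chi\gamma+dd^cu$. Since $\gamma$ and $T$ are closed, Stokes' theorem gives
$$\int\alpha^2\wedge T=\int\chi^2\gamma^2\wedge T-2\int d\chi\wedge d^cu\wedge\gamma\wedge T,$$
and the claim follows by integrating \eqref{alex}.
\end{proof}

On a compact manifold, the last term in Lemma \ref{index} cannot in general be made small, because the K\"ahler
class is a positive direction for the intersection form. When the volume is infinite, this obstruction disappears.

\begin{prop}\label{hardy}
Under the hypotheses of Theorem \ref{gamma}, there is a constant $H=H(m,\varepsilon,K)>0$ such that every test function $\chi$ satisfies
\begin{eqnarray}
\int\sigma^2\chi^2d\mu&\leq& H\int\sigma|\nabla\chi|^2d\mu, \label{h1}\\
\int\sigma\chi^2d\mu&\leq& H\int|\nabla\chi|^2d\mu. \label{h0}
\end{eqnarray}
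\end{prop}
\begin{proof}
An $L^2$ function orthogonal to $\Delta(C_c^\infty(M))$ is harmonic. By results of Yau \cite{yau}, an $L^2$ harmonic function on a complete manifold is
constant, and a complete non-compact manifold with $\Ric\geq0$ has infinite volume. Thus $\Delta(C_c^\infty(M))$ is dense in $L^2$.

Let $\chi,u\in C_c^\infty(M)$. Since $\varepsilon\sigma\omega\leq\gamma\leq\sigma\omega$, Lemma \ref{index} with $j=0$, together with
\eqref{comp} and \eqref{cs}, yields
$$\int\sigma^2\chi^2d\mu\leq C\int\sigma|\nabla\chi||\nabla u|\,d\mu+C\int(2\sigma\chi+\Delta u)^2d\mu$$
with $C=C(m,\varepsilon)$. By \eqref{boch}, the first integral on the right is at most
$$K^{1/2}\left(\int\sigma|\nabla\chi|^2d\mu\right)^{1/2}\|\Delta u\|_{L^2}.$$
Letting $\Delta u$ tend to $-2\sigma\chi$ in $L^2$, we obtain \eqref{h1} with the constant $H_1=4C^2K$.

Next, \eqref{h1} and \eqref{boch} together imply that
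$$\|\sigma\chi\|_{L^2}\leq (H_1K)^{1/2}\|\Delta\chi\|_{L^2}$$
for $\chi\in C_c^\infty(M)$. As $g$ is complete, $\Delta$ is essentially self-adjoint on $C_c^\infty(M)$, so this
extends to the whole domain of its closure. The Heinz inequality \cite{heinz} says that if $P$ and $Q$ are non-negative
self-adjoint operators, the domain of $Q$ contains that of $P$, and $\|Q\chi\|\leq\|P\chi\|$ there, then
$\|Q^{1/2}\chi\|\leq\|P^{1/2}\chi\|$ on the domain of $P^{1/2}$. Taking $Q$ to be multiplication by $\sigma$ and
$P=-(H_1K)^{1/2}\Delta$, we get \eqref{h0} with the constant $(H_1K)^{1/2}$.
\end{proof}

In complex dimension two, nothing more is needed.

\begin{thm}\label{two}
Theorem \ref{gamma} holds when $m=2$.
\end{thm}
\begin{proof}
Putting $\chi=\zeta^2$ in \eqref{h1} and using the Cauchy-Schwarz inequality, we find that
$$\int\sigma^2\zeta^4d\mu\leq 16H^2\int|\nabla\zeta|^4d\mu$$
for every test function $\zeta$. Let $\varrho$ be the distance from a base point, and for $r\geq 2$ let $\zeta$ equal $1$ where $\varrho\leq r$, equal
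$2-\log\varrho/\log r$ where $r\leq\varrho\leq r^2$, and vanish elsewhere. Balls of radius $\varrho$ have volume $O(\varrho^4)$ by Bishop's inequality,
so the right side is $O((\log r)^{-3})$. Letting $r\to\infty$ shows that $\sigma\equiv0$, and hence that $\gamma\equiv 0$.
\end{proof}

\begin{rmk}
The same proof works in any dimension if the volume growth is at most quartic. In general, balls may have volume of order $r^{2m}$, so
we need to estimate the integral of $\sigma^m$ instead of that of $\sigma^2$. This means using Lemma \ref{index} with $j>0$.
We have no Bochner formula for the operators that then appear, and a different mechanism is required.
\end{rmk}

\section{Localizing the Hodge Index Theorem}\label{local}

In this section, $(M,g,J)$ is any complete K\"ahler manifold of complex dimension $m\geq 2$, with no hypothesis on its curvature.
We suppose given a second K\"ahler form $\Omega$ and a smooth function $w$ such that
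\begin{equation}\label{qc}
w\geq1,\qquad \varepsilon w\,\omega\leq\Omega\leq w\,\omega .
\end{equation}
From now on, $C$ denotes a constant that depends only on $m$ and $\varepsilon$, and may change from line to line.
For a function or vector field $u$, we write
$$\|u\|_j^2=\int|u|^2w^jd\mu .$$

Our first aim is to trade a function $\chi$, measured with the weight $w^{j+2}$, for a function $\varphi$ of comparable size,
measured with the weight $w^j$. The obvious candidate is $w\chi$, but we know nothing about the gradient of $w$, and so
have to smooth this function. Part (d) of the next lemma says that smoothing does not destroy its norm.

\begin{lem}\label{smooth}
Let $0\leq j\leq m-2$, let $t>0$, and let $\chi\in C_c^\infty(M)$. Then there is a smooth function $\varphi$ on $M$ with the following properties:
\begin{enumerate}
\item[\rm(a)] $\|\varphi\|_j^2+t\|\nabla\varphi\|_j^2\leq C\|\chi\|_{j+2}^2$;
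\item[\rm(b)] $\int|\varphi|w^jd\mu\leq C\int|\chi|w^{j+1}d\mu$;
\item[\rm(c)] $\|\psi\varphi\|_j^2\leq Ct\,\|\nabla\psi\|_{L^\infty}^2\|\chi\|_{j+2}^2$ for every bounded Lipschitz function $\psi$ that vanishes on the support of $\chi$;
\item[\rm(d)] $\|\chi\|_{j+2}^2\leq C\|\varphi\|_j^2+Ct\|\nabla\chi\|_{j+2}^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $T=\Omega^j\wedge\omega^{m-2-j}$, and define a measure, an operator and a symmetric bilinear form by
$$d\nu=\omega^2\wedge T,\qquad Lu=\frac{dd^cu\wedge\omega\wedge T}{\omega^2\wedge T},\qquad
\mathcal{E}(u,v)=\int du\wedge d^cv\wedge\omega\wedge T .$$
Since $\omega\wedge T$ is closed, $\int v\,Lu\,d\nu=-\mathcal{E}(u,v)$ for $u,v\in C_c^\infty(M)$. By \eqref{comp}, we have $d\nu\asymp w^jd\mu$, and the integrand of
$\mathcal{E}(u,u)$ equals $|du|_h^2\,d\nu$ for a smooth Riemannian metric $h$ with $C^{-1}g\leq h\leq Cg$. Thus $L$ is the Laplacian of the
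weighted manifold $(M,h,\nu)$, and $h$ is complete. We will use two standard facts about such operators
\cite[Chapters 5 and 11]{grig}. First, $L$ is essentially self-adjoint on $C_c^\infty(M)\subset L^2(\nu)$. Second,
the resolvent $(1-tL)^{-1}$ of its closure is sub-Markovian, and so does not increase $L^1(\nu)$ norms.

Now set
$$f=\chi\,\frac{\Omega\wedge\omega\wedge T}{\omega^2\wedge T},\qquad\varphi=(1-tL)^{-1}f .$$
Then $|f|\leq w|\chi|$, which proves (b), and $\varphi$ is smooth by elliptic regularity. For every $v$ in the domain of the closure of $\mathcal{E}$, we have
\begin{equation}\label{weak}
\int\varphi v\,d\nu+t\,\mathcal{E}(\varphi,v)=\int fv\,d\nu .
\end{equation}
Taking $v=\varphi$ proves (a). For (c), we use Gaffney's device \cite{gaffney} and take $v=\psi^2\varphi$. The right side of \eqref{weak} is then zero, while
$$\mathcal{E}(\varphi,\psi^2\varphi)=\mathcal{E}(\psi\varphi,\psi\varphi)-\int\varphi^2|d\psi|_h^2\,d\nu .$$
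Hence $\int\psi^2\varphi^2d\nu\leq t\int\varphi^2|d\psi|_h^2\,d\nu$, and (c) follows from (a).

To prove (d), apply Lemma \ref{index} to the closed form $\Omega$ and the function $tu$, where $u\in C_c^\infty(M)$. In view of \eqref{comp} and \eqref{cs}, this gives
\begin{eqnarray*}
\|\chi\|_{j+2}^2&\leq& Ct\int|\nabla\chi||\nabla u|\,w^{j+1}d\mu+C\int(f+tLu)^2d\nu\\
&\leq& Ct\|\nabla\chi\|_{j+2}\|\nabla u\|_j+C\|f+tLu\|_j^2 .
\end{eqnarray*}
By essential self-adjointness, we may let $u\to\varphi$ and $Lu\to L\varphi$ in $L^2(\nu)$. Then $\|\nabla(u-\varphi)\|_j\to0$ as well.
Since $f+tL\varphi=\varphi$, we conclude with the help of (a) that
$$\|\chi\|_{j+2}^2\leq Ct^{1/2}\|\nabla\chi\|_{j+2}\|\chi\|_{j+2}+C\|\varphi\|_j^2 .$$
Young's inequality now yields (d).
\end{proof}

Properties (a) and (b) are suited to inequalities of Nash type \cite{nash}. We use these in the additive form
that Wang \cite{wang} calls a super-Poincar\'e inequality.

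\begin{defn}
Let $U\subset M$ be open, and let $\lambda,\beta>0$. We say that the weight $w^j$ has {\bf property} $N(U;\lambda,\beta)$ if
$$\|u\|_j^2\leq\lambda\|\nabla u\|_j^2+\beta\left(\int|u|w^jd\mu\right)^2$$
for every test function $u$ supported in $U$.
\end{defn}

Let $B(x,r)$ denote the open ball of radius $r$ about $x$ with respect to $g$. The following is the main step of the argument.

\begin{prop}\label{step}
There is a constant $C_1=C_1(m,\varepsilon)\geq1$ for which the following holds. Let $0\leq j\leq m-2$, let $\varrho,r>0$, and suppose that
$w^j$ has property $N(B(x,\varrho+r);\lambda,\beta)$ with $\lambda\leq r^2/C_1$. Then every test function $\chi$ supported in $B(x,\varrho)$ satisfies
\begin{equation}\label{gain}
\|\chi\|_{j+2}^2\leq C_1\lambda\|\nabla\chi\|_{j+2}^2+C_1\beta\left(\int|\chi|w^{j+1}d\mu\right)^2 .
\end{equation}
In particular, $w^{j+2}$ has property $N(B(x,\varrho);C_1\lambda,C_1\beta)$.
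\end{prop}
\begin{proof}
We may assume that $\chi$ is smooth. Write $X=\|\chi\|_{j+2}^2$ and $Y=\int|\chi|w^{j+1}d\mu$. Let $\varphi$ be given by Lemma \ref{smooth} with
$t=\Lambda\lambda$, where $\Lambda$ is to be chosen. Take a test function $0\leq\zeta\leq1$, supported in $B(x,\varrho+r)$, with $\zeta=1$ on $B(x,\varrho)$
and $|\nabla\zeta|\leq2/r$. Applying the hypothesis to $\zeta\varphi$, and then using (a) and (b), we get
\begin{eqnarray*}
\|\zeta\varphi\|_j^2&\leq&2\lambda\|\nabla\varphi\|_j^2+\frac{8\lambda}{r^2}\|\varphi\|_j^2+\beta\left(\int|\varphi|w^jd\mu\right)^2\\
&\leq& C\left(\frac1\Lambda+\frac{\lambda}{r^2}\right)X+C\beta Y^2 .
\end{eqnarray*}
By (c), we also have $\|(1-\zeta)\varphi\|_j^2\leq C\Lambda\lambda r^{-2}X$. Substituting both estimates into (d) gives
$$X\leq C_0\left(\frac1\Lambda+(1+\Lambda)\frac{\lambda}{r^2}\right)X+C_0\Lambda\lambda\|\nabla\chi\|_{j+2}^2+C_0\beta Y^2$$
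for some $C_0=C_0(m,\varepsilon)\geq1$. Choose $\Lambda=4C_0$ and $C_1=4C_0(1+\Lambda)$. The first term on the right is then at most $X/2$,
and \eqref{gain} follows. The last assertion holds because $w\geq1$.
\end{proof}

\begin{rmk}
No Poincar\'e or doubling property of the weights has been assumed. It is the closedness of $\Omega$ that produces these estimates.
Since the exponent rises by two at each step, we will need two starting points, namely $j=0$ and $j=1$.
\end{rmk}

\section{The High-Dimensional Case}\label{high}

We now return to the hypotheses of Theorem \ref{gamma}, and write $V(x,r)$ for the volume of $B(x,r)$. By the Bishop-Gromov theorem,
$V(x,r)/r^{2m}$ is non-increasing in $r$ and at most its Euclidean value. In particular, $V(x,2r)\leq4^mV(x,r)$.
The starting point $j=0$ is a well-known consequence of $\Ric\geq0$.

\begin{lem}\label{nashlem}
For all $x\in M$, $r>0$ and $\theta\in(0,1]$, the constant weight $1$ has property
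$$N\Big(B(x,(m+2)r);~\theta r^2,~\frac{C}{\theta^{m}V(x,r)}\Big).$$
\end{lem}
\begin{proof}
Buser's Poincar\'e inequality \cite{buser,sc} says that, when $\Ric\geq 0$, every ball $B$ of radius $\ell$ satisfies
$$\int_Bu^2d\mu\leq C(m)\,\ell^2\int_B|\nabla u|^2d\mu+\frac{1}{\mu(B)}\left(\int_Bu\,d\mu\right)^2 .$$
Let $\ell=c\,\theta^{1/2}r$ with $c\leq1$, and choose a maximal $\ell$-separated subset $\{y_i\}$ of $B(x,(m+2)r)$. The balls $B(y_i,\ell)$ cover
$B(x,(m+2)r)$. By Bishop-Gromov, their overlap is bounded in terms of $m$, and
$$V(y_i,\ell)\geq\left(\frac{\ell}{(m+3)r}\right)^{2m}V(y_i,(m+3)r)\geq\left(\frac{c}{m+3}\right)^{2m}\theta^mV(x,r).$$
The claim follows by summing over $i$ and taking $c=c(m)$ small.
\end{proof}

The starting point $j=1$ requires some information about $\sigma$. We isolate this as a hypothesis, since it will be verified in two different ways.

\begin{prop}\label{rh}
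There is a constant $\theta_0=\theta_0(m,\varepsilon)\in(0,1)$ for which the following holds. Let $0<\theta\leq\theta_0$ and $a,r>0$, and suppose that
\begin{equation}\label{start}
\int\sigma u^2d\mu\leq\theta\int(a+r^2\sigma)|\nabla u|^2d\mu
\end{equation}
for all test functions $u$. Set $w=1+r^2\sigma/a$. Then, for every $x\in M$ and every integer $p$ with $2\leq p\leq m$,
\begin{equation}\label{rhi}
\int_{B(x,r)}w^pd\mu\leq C\theta\int_{B(x,2r)-B(x,r)}w^pd\mu+\frac{C}{\theta^mV(x,r)}\left(\int_{B(x,2r)}w^{p-1}d\mu\right)^2 .
\end{equation}
\end{prop}
\begin{proof}
The K\"ahler form $\Omega=\omega+r^2\gamma/a$ and the function $w$ satisfy \eqref{qc}, with the same $\varepsilon$ for all $a$ and $r$.
Let $U=B(x,(m+2)r)$, and let $\beta=C\theta^{-m}/V(x,r)$ be as in Lemma \ref{nashlem}. If $u$ is a test function supported in $U$, then that lemma and
\eqref{start} give
$$\|u\|_1^2=\int u^2d\mu+\frac{r^2}{a}\int\sigma u^2d\mu\leq\theta r^2\|\nabla u\|_0^2+\beta\left(\int|u|\,d\mu\right)^2+\theta r^2\|\nabla u\|_1^2 .$$
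Since $w\geq1$, both $w^0$ and $w^1$ therefore have property $N(U;2\theta r^2,\beta)$.

Let $\theta_0=1/(2C_1^m)$. Beginning with $j=0$ if $p$ is even, and with $j=1$ if $p$ is odd, we apply Proposition \ref{step}
a total of $\lfloor p/2\rfloor$ times. Each application reduces the radius by $r$ and multiplies $\lambda$ and $\beta$ by $C_1$, and our choice of $\theta_0$ ensures that
$\lambda\leq r^2/C_1$ each time. At the last step, \eqref{gain} yields
$$\|\chi\|_p^2\leq 2C_1^m\theta r^2\|\nabla\chi\|_p^2+C_1^m\beta\left(\int|\chi|w^{p-1}d\mu\right)^2$$
for all test functions $\chi$ supported in $B(x,2r)$. It remains to choose $0\leq\chi\leq1$ with $\chi=1$ on $B(x,r)$ and $|\nabla\chi|\leq2/r$.
\end{proof}

We first use this with $a$ large, to show that $\sigma$ decays quadratically in an $L^m$ sense.

\begin{prop}\label{morrey}
For each integer $p$ with $1\leq p\leq m$, there is a constant $A_p=A_p(m,\varepsilon,K)$ such that
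$$I_p(x,r):=\frac{1}{V(x,r)}\int_{B(x,r)}(r^2\sigma)^pd\mu\leq A_p$$
for all $x\in M$ and $r>0$.
\end{prop}
\begin{proof}
For $p=1$, apply \eqref{h0} to the cut-off function $\chi$ that was just used. Now let $2\leq p\leq m$, and assume the result for $p-1$.
For $\theta\in(0,\theta_0]$, set $a=H/\theta$. By \eqref{h0}, condition \eqref{start} then holds for every $r$.
Multiply \eqref{rhi} by $a^p/V(x,r)$, and note that
$$(r^2\sigma)^p\leq (aw)^p\leq2^p\left[a^p+(r^2\sigma)^p\right].$$
By the inductive hypothesis and volume doubling, the last term of \eqref{rhi} makes a contribution that is bounded independently of $x$ and $r$. Hence
$$I_p(x,r)\leq C\theta\,I_p(x,2r)+A,$$
where $A$ depends on $m$, $\varepsilon$, $K$ and $\theta$, but $C$ does not depend on $\theta$.

We remove the first term on the right by a standard absorption argument; cf.\ \cite{simon}. By Bishop-Gromov, $B(x,2r)$ is covered by at most $C$ balls of
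radius $r/2$ with centers in $B(x,2r)$, and each of these has volume at most $CV(x,2r)$. Thus $I_p(x,2r)\leq C\sup_{y\in B(x,2r)}I_p(y,r/2)$.
Fixing $\theta=\theta(m,\varepsilon)$ small enough, we obtain
$$I_p(x,r)\leq\frac12\sup_{y\in B(x,2r)}I_p(y,r/2)+A$$
for all $x$ and $r$. Iterating this $k$ times gives
$$I_p(x,r)\leq2^{-k}\sup_{y\in B(x,4r)}I_p(y,2^{-k}r)+2A .$$
Since $\sigma$ is bounded on $B(x,5r)$, the first term tends to zero as $k\to\infty$. We may therefore take $A_p=2A$.
\end{proof}

This disposes of every case except that of Euclidean volume growth, for which we use Proposition \ref{rh} again, now with $a$ small.

\begin{thm}\label{all}
Under the hypotheses of Theorem \ref{gamma}, the trace $\sigma$ vanishes identically.
\end{thm}
\begin{proof}
Fix $x\in M$, write $B_r=B(x,r)$, and let $v=\lim_{r\to\infty}V(x,r)/r^{2m}$. Letting $r\to\infty$ in Proposition \ref{morrey} shows that
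$$\int\sigma^md\mu\leq A_mv<\infty .$$
If $v=0$, we are done. Suppose then that $v>0$. A complete manifold of real dimension $2m>2$ with $\Ric\geq0$ and Euclidean volume growth satisfies the Sobolev inequality \cite{sc}
$$\|u\|_{L^{2m/(m-1)}}^2\leq S\int|\nabla u|^2d\mu$$
for all test functions $u$, with some constant $S$.

Let $\theta=\theta_0$, and fix an arbitrary $a>0$. We claim that \eqref{start} holds for all sufficiently large $r$. Let $E_r$ be the set on which
$\theta r^2\sigma\geq H$. By \eqref{h1},
$$\int_{E_r}\sigma u^2d\mu\leq\frac{\theta r^2}{H}\int\sigma^2u^2d\mu\leq\theta r^2\int\sigma|\nabla u|^2d\mu .$$
On the complement, the H\"older and Sobolev inequalities give
$$\int_{M-E_r}\sigma u^2d\mu\leq S\left(\int_{M-E_r}\sigma^md\mu\right)^{1/m}\int|\nabla u|^2d\mu .$$
Since $\sigma\in L^m$, and since $\sigma<H/(\theta r^2)$ on $M-E_r$, dominated convergence shows that the coefficient on the right
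tends to zero as $r\to\infty$. It is thus eventually less than $\theta a$, which proves the claim.

We may therefore apply \eqref{rhi} with $p=m$. After multiplying by $(a/r^2)^m$ and using $V(x,r)\geq vr^{2m}$, it reads
\begin{eqnarray}
\int_{B_r}\sigma^md\mu&\leq& C\int_{B_{2r}-B_r}\left(\frac{a}{r^2}+\sigma\right)^md\mu \nonumber\\
&&+~\frac{Ca^{2-m}}{v}\left(\frac{1}{r^2}\int_{B_{2r}}\left(\frac{a}{r^2}+\sigma\right)^{m-1}d\mu\right)^2 . \label{last}
\end{eqnarray}
Because $\sigma\in L^m$ and $V(x,2r)\leq Cr^{2m}$, the first term on the right is at most $Ca^m+o(1)$ as $r\to\infty$.
Moreover, for any fixed $\varrho$, H\"older's inequality gives
$$\frac{1}{r^2}\int_{B_{2r}}\sigma^{m-1}d\mu\leq\frac{1}{r^2}\int_{B_\varrho}\sigma^{m-1}d\mu+C\left(\int_{M-B_\varrho}\sigma^md\mu\right)^{(m-1)/m},$$
so the left side tends to zero as $r\to\infty$. The expression that is squared in \eqref{last} is therefore at most $Ca^{m-1}+o(1)$.
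Passing to the limit, we find that
$$\int\sigma^md\mu\leq C\left(1+\frac1v\right)a^m .$$
Here $C$ does not depend on $a$, and $a>0$ was arbitrary. Hence $\sigma\equiv0$.
\end{proof}

Since $0\leq\gamma\leq\sigma\omega$, this completes the proof of Theorem \ref{gamma}.

\section{The Compactness Theorem}

It remains to check \eqref{boch} when $\gamma$ is dominated by the Ricci form. This gives Theorem \ref{beta}, in the following form:

\begin{thm}\label{myers}
Let $(M,g,J)$ be a complete non-compact K\"ahler manifold of complex dimension $m\geq2$, and let $\gamma$ be a closed, pinched $(1,1)$-form with
$\gamma\leq\rho$. Then $\gamma\equiv0$.
\end{thm}
\begin{proof}
By hypothesis, $\Ric\geq\varepsilon\sigma g\geq0$. For $u\in C_c^\infty(M)$, Bochner's formula therefore gives
$$\int(\Delta u)^2d\mu=\int\left(|\nabla^2u|^2+\Ric(\nabla u,\nabla u)\right)d\mu\geq\varepsilon\int\sigma|\nabla u|^2d\mu .$$
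Thus \eqref{boch} holds with $K=1/\varepsilon$, and Theorem \ref{gamma} applies.
\end{proof}

If $g$ is Ricci-pinched, then $\rho$ is itself a closed, pinched $(1,1)$-form. When $M$ is non-compact, Theorem \ref{myers} with $\gamma=\rho$
shows that $\rho\equiv0$. This proves Theorem \ref{alpha}.

\begin{rmk}
In particular, a complete Ricci-pinched K\"ahler manifold with $m\geq2$ and $s>0$ is a Fano manifold. Conversely, every Fano manifold
carries such a metric, by Yau's solution of the Calabi conjecture. Our proof depends throughout on the closedness of $\rho$ and $\omega$,
and we make no claim about Ricci-pinched metrics that are not K\"ahler.
\end{rmk}

\appendix
\makeatletter
\def\@seccntformat#1{Appendix\ \csname the#1\endcsname :\quad}
\makeatother

\section{Slowly Degenerating Pinching}

Let $m\geq2$ and $\delta>0$. We use the standard $\mathbf{U}(m)$-invariant ansatz to construct a complete K\"ahler metric on $\CC^m$ with
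\begin{equation}\label{slow}
\Ric\geq\frac{c}{(\log(2+r))^{1+\delta}}\,s\,g>0,
\end{equation}
where $r$ is the distance from the origin and $c>0$ is a constant.

Put $t=\log|z|^2$. For any function $P(t)$, the eigenvalues of $dd^cP$ relative to $dd^c|z|^2$ are $e^{-t}P'$, with multiplicity $m-1$, and $e^{-t}P''$.
Choose a smooth function $y(t)$ with $y'>0$ that equals $e^t$ for $t\ll0$ and $1-t^{-\delta}$ for $t\gg0$, and set
$$F(t)=\int_{-\infty}^ty(\tau)\,d\tau,\qquad x(t)=\left(m\int_{-\infty}^te^{m\tau-F(\tau)}d\tau\right)^{1/m}.$$
Let $\omega=dd^cP$, where $P'=x$. Near the origin, $x/|z|^2$ is a smooth positive function of $|z|^2$, so $\omega$ is a K\"ahler form on all of $\CC^m$.
Since $x^{m-1}x'=e^{mt-F}$, we have $\omega^m=e^{-F}(dd^c|z|^2)^m$, and hence $\rho=dd^cF>0$. Away from the origin, the eigenvalues of $\rho$ relative to
$\omega$ are $y/x$ and $y'/x'$.

By l'H\^opital's rule, $x'/x\to(m-1)/m$ as $t\to\infty$. Radial arc length is a constant multiple of $\sqrt{x'}\,dt$, so the metric is complete,
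and $\log r$ is comparable to $t$ for large $t$. The ratio of the two Ricci eigenvalues is $(y'/y)(x/x')$, which is comparable to $t^{-1-\delta}$ for large $t$.
This proves \eqref{slow}.

\begin{thebibliography}{99}

\bibitem{alex}
{\sc A.~D. Alexandrov}, {\em Zur Theorie der gemischten Volumina von konvexen K\"orpern, IV}, Mat. Sbornik (N.S.), 3 (1938), pp.~227--251.

\bibitem{buser}
{\sc P.~Buser}, {\em A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. (4), 15 (1982), pp.~213--230.

\bibitem{chenzhu}
{\sc B.-L. Chen and X.-P. Zhu}, {\em Complete Riemannian manifolds with pointwise pinched curvature}, Invent. Math., 140 (2000), pp.~423--452.

\bibitem{cln}
{\sc B.~Chow, P.~Lu, and L.~Ni}, {\em Hamilton's Ricci Flow}, vol.~77 of Graduate Studies in Mathematics, Amer. Math. Soc., Providence, RI, 2006.

\bibitem{dss1}
{\sc A.~Deruelle, F.~Schulze, and M.~Simon}, {\em Initial stability estimates for Ricci flow and three dimensional Ricci-pinched manifolds}.
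\newblock e-print arXiv:2203.15313, 2022.

\bibitem{dss2}
{\sc A.~Deruelle, F.~Schulze, and M.~Simon}, {\em On the Hamilton-Lott conjecture in higher dimensions}.
\newblock e-print arXiv:2403.00708, 2024.

\bibitem{gaffney}
{\sc M.~P. Gaffney}, {\em The conservation property of the heat equation on Riemannian manifolds}, Comm. Pure Appl. Math., 12 (1959), pp.~1--11.

\bibitem{gehring}
{\sc F.~W. Gehring}, {\em The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math., 130 (1973), pp.~265--277.

\bibitem{grig}
{\sc A.~Grigor'yan}, {\em Heat Kernel and Analysis on Manifolds}, vol.~47 of AMS/IP Studies in Advanced Mathematics, Amer. Math. Soc., Providence, RI, 2009.

\bibitem{gromov}
{\sc M.~Gromov}, {\em Convex sets and K\"ahler manifolds}, in Advances in Differential Geometry and Topology, World Scientific, 1990, pp.~1--38.

\bibitem{ham}
{\sc R.~S. Hamilton}, {\em Convex hypersurfaces with pinched second fundamental form}, Comm. Anal. Geom., 2 (1994), pp.~167--172.

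\bibitem{hl}
{\sc H.-J. Hein and C.~LeBrun}, {\em Mass in K\"ahler geometry}, Comm. Math. Phys., 347 (2016), pp.~183--221.

\bibitem{heinz}
{\sc E.~Heinz}, {\em Beitr\"age zur St\"orungstheorie der Spektralzerlegung}, Math. Ann., 123 (1951), pp.~415--438.

\bibitem{hk}
{\sc G.~Huisken and T.~K\"orber}, {\em Inverse mean curvature flow and Ricci-pinched three-manifolds}, J. Reine Angew. Math., 814 (2024), pp.~1--8.

\bibitem{lt1}
{\sc M.-C. Lee and P.~M. Topping}, {\em Three-manifolds with non-negatively pinched Ricci curvature}.
\newblock e-print arXiv:2204.00504, 2022.

\bibitem{lt2}
{\sc M.-C. Lee and P.~M. Topping}, {\em Manifolds with PIC1 pinched curvature}.
\newblock e-print arXiv:2211.07623, 2022.

\bibitem{liu}
{\sc G.~Liu}, {\em Complete K\"ahler manifolds with nonnegative Ricci curvature}.
\newblock e-print arXiv:2404.08537, 2024.

\bibitem{lott}
{\sc J.~Lott}, {\em On 3-manifolds with pointwise pinched nonnegative Ricci curvature}, Math. Ann., 388 (2024), pp.~2787--2806.

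\bibitem{nash}
{\sc J.~Nash}, {\em Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math., 80 (1958), pp.~931--954.

\bibitem{nigap}
{\sc L.~Ni}, {\em An optimal gap theorem}, Invent. Math., 189 (2012), pp.~737--761.

\bibitem{niwu}
{\sc L.~Ni and B.~Wu}, {\em Complete manifolds with nonnegative curvature operator}, Proc. Amer. Math. Soc., 135 (2007), pp.~3021--3028.

\bibitem{sc}
{\sc L.~Saloff-Coste}, {\em Aspects of Sobolev-Type Inequalities}, vol.~289 of London Math. Soc. Lecture Note Series, Cambridge University Press, 2002.

\bibitem{simon}
{\sc L.~Simon}, {\em Schauder estimates by scaling}, Calc. Var. Partial Differential Equations, 5 (1997), pp.~391--407.

\bibitem{wang}
{\sc F.-Y. Wang}, {\em Functional inequalities for empty essential spectrum}, J. Funct. Anal., 170 (2000), pp.~219--245.

\bibitem{yau}
{\sc S.-T. Yau}, {\em Some function-theoretic properties of complete Riemannian manifold and their applications to geometry}, Indiana Univ. Math. J., 25 (1976), pp.~659--670.

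\end{thebibliography}
\end{document}
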